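\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Souls of singular Riemannian foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Riemannian submersion with connected fibers, defined on a complete manifold of nonnegative curvature, maps a soul of the total space onto a soul of the base. This is a special case of a soul theorem for arbitrary singular Riemannian foliations. Its main step shows that, when the leaf space is compact, each soul meets each leaf.
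\end{abstract}

\noindent\textbf{AMS Classification:} Primary: 53C12, 53C20. Secondary: 57R30, 55N30.

\noindent\textbf{Keywords:} soul, nonnegative curvature, Riemannian submersion, singular Riemannian foliation, cohomology with compact supports.

\tableofcontents

\section{Introduction}

A complete manifold of nonnegative sectional curvature contains a soul, that is, a compact totally convex submanifold without boundary, and the soul carries its homotopy type (\citet{CG72}). Riemannian submersions preserve nonnegative curvature and are the main source of examples. It is therefore natural to ask whether a Riemannian submersion takes a soul to a soul. This question was studied by \citet{Wa94}. To our knowledge, it has not been answered in general.

The best understood case is that of Euclidean space. \citet{GW97} lifted the soul construction from the base to $\R^n$ and showed that the soul of the base is a point whose fiber is an affine subspace. This is the first step in the classification of the metric fibrations of $\R^n$ (\citet{GW01}, \citet{SW20}). \citet{Bo07} obtained an affine leaf for foliations of $\R^n$ with singular leaves, and \citet{FGLT15} studied Riemannian foliations of contractible manifolds by topological methods. In these works the total space is contractible.

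We answer the question affirmatively for all Riemannian submersions with connected fibers (Theorem~\ref{thm:sub}). We do so by proving a soul theorem for singular Riemannian foliations (Theorem~\ref{thm:main}), with no restriction on the topology of the manifold, on the singularities, or on the leaves. Two consequences concern manifolds with some positive curvature. If the soul is a point, then one leaf closure is totally convex. On an open manifold of positive curvature, a foliation without dense leaves has a leaf consisting of a single point.

The proof has two steps. The first one produces a totally convex union of leaves with compact leaf space. It adapts the construction of \citet{GW97} and \citet{Bo07}, and the idea is theirs.

The second step shows that a soul of this submanifold meets all its leaves. The soul is built from rays that need not be horizontal, so its construction takes no account of the foliation. We use a topological theorem instead (Theorem~\ref{thm:top}): on a simply connected manifold, the first nonzero compactly supported cohomology group restricts isomorphically to every leaf. For a fiber bundle this is a standard spectral sequence argument, in the spirit of \citet{Go79}. In the presence of singular leaves, the cohomology of a leaf changes from one stratum to the next. We correct this by taking all finite covers of the leaves at once, which yields a local system on the whole manifold.

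\paragraph{Outline of the paper.}
Section~\ref{sec:prelim} collects the facts about convex sets and foliations that are needed later. Section~\ref{sec:sub} states the results for submersions, where the mechanism is easiest to see. The foliated soul construction is carried out in Section~\ref{sec:construction}, and the cohomology of the leaves is studied in Section~\ref{sec:cohomology}. The two are combined in Section~\ref{sec:soul}. In Section~\ref{sec:comparison} we compare the foliated construction with the classical one in the base and deduce the theorem on submersions. The examples of Section~\ref{sec:examples} show the role of the hypotheses. An appendix describes the tubes around noncompact leaves.

\paragraph{Notations and conventions.}
Manifolds are smooth, and Riemannian manifolds are connected unless they arise as fibers of a tube projection. Nonnegative curvature always refers to sectional curvature. A leaf is called closed if it is a closed subset; it need not be compact. We write $H^i_c$ for cohomology with compact supports and real coefficients. A \emph{finite cover} is a connected covering space with finitely many sheets. For a ray $c$ in a metric space, $b_c(x)=\lim_{t\to\infty}\bigl(t-d(x,c(t))\bigr)$ is its Busemann function.

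\section{Convex sets and singular Riemannian foliations}\label{sec:prelim}

\subsection{Souls}

A subset of a complete Riemannian manifold is \emph{totally convex} if it contains every geodesic segment whose endpoints lie in it.

\begin{definition}
A \emph{soul} of a complete manifold of nonnegative curvature is a nonempty compact totally convex submanifold without boundary.
\end{definition}

A compact manifold is a soul of itself. We use the following results, all of which can be found in \citet{CG72}.

\begin{theorem}\label{thm:CG}
Let $M$ be complete with nonnegative curvature.
\begin{enumerate}
\item Busemann functions on $M$ are convex.
\item A nonempty closed totally convex set $C$ is a topological manifold with possibly empty boundary $\partial C$. Its interior is a smooth totally geodesic submanifold. If $\partial C\neq\emptyset$, then $d(\cdot,\partial C)$ is concave along geodesics in $C$.
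\item $M$ has a soul, and the inclusion of any soul is a homotopy equivalence.
\item {\rm(Toponogov)} A line in $M$ determines an isometric splitting $M=M'\times\R$. The Busemann functions of its two halves are the last coordinate and its negative.
\end{enumerate}
\end{theorem}

By (3), all souls of $M$ have the same dimension.

\subsection{Foliations}

A \emph{singular Riemannian foliation} $\F$ of a complete manifold $M$ is a partition into connected injectively immersed submanifolds, the leaves, with two properties. The tangent spaces of the leaves are spanned by smooth vector fields tangent to all leaves, and a geodesic orthogonal to one leaf is orthogonal to every leaf it meets (see \citet{Mo88}). A set is \emph{saturated} if it is a union of leaves, and a function is \emph{basic} if it is constant on leaves. The closures of the leaves form again a singular Riemannian foliation (\citet{AR17}).

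Suppose that the leaves are closed. Then they are embedded and equidistant. The leaf space $B=M/\F$ is a proper geodesic metric space, and the projection $\pi:M\to B$ maps closed balls onto closed balls of the same radius. In particular, the distance to a saturated set is basic. Minimizing segments, rays and lines in $B$ lift to minimizing segments, rays and lines in $M$ through any point of the corresponding leaf.

The local structure we need is the following form of the slice theorem of \citet{MR19}. Since our leaves are noncompact, a proof is given in the appendix.

\begin{proposition}\label{prop:tube}
Let $L_0$ be a leaf of a singular Riemannian foliation with closed leaves on a complete manifold. For all small $\varepsilon>0$,\begin{enumerate}
\item the normal exponential map is a diffeomorphism from the normal vectors of length less than $\varepsilon$ onto the saturated set $U=\{d(\cdot,L_0)<\varepsilon\}$;
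\item if $p:U\to L_0$ is the resulting projection and $L\subseteq U$ is a leaf, then $p:L\to L_0$ is a fiber bundle with compact fibers. It has Riemannian metrics on the fibers and a connection whose parallel transports are isometries.
\end{enumerate}
\end{proposition}

We call $U$ a \emph{tube} around $L_0$. The fibers in (2) may be disconnected.

\section{The submersion case}\label{sec:sub}

We first state what the results say when the leaves are the fibers of a Riemannian submersion. The proofs are given later in the general setting.

Recall the construction of \citet{CG72} in a complete manifold $B$ of nonnegative curvature, starting at a point $o\in B$. Let $C_0$ be the set on which $b_c\le0$ for all rays $c$ issuing from $o$. If $\partial C_i\neq\emptyset$, let $C_{i+1}$ be the set of points of $C_i$ at maximal distance from $\partial C_i$. The process stops at a soul $\Sigma$, which we call the soul of $B$ \emph{determined by} $o$.

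\begin{theorem}[Submersions preserve souls]\label{thm:sub}
Let $M$ be complete with nonnegative curvature and let $\pi:M\to B$ be a Riemannian submersion with connected fibers. Let $\Sigma$ be the soul of $B$ determined by any point. Then $\pi^{-1}(\Sigma)$ is totally convex. Every soul $S$ of $\pi^{-1}(\Sigma)$ is a soul of $M$, and $\pi(S)=\Sigma$.
\end{theorem}

This is proved in Section~\ref{sec:comparison}. To see why $\pi|_S$ should be onto, assume that $B$ is compact and $M$ is simply connected. The groups $H^i_c$ of the fibers form constant sheaves on $B$. The Leray spectral sequence then shows that the first nonzero group $H^r_c(M)$ restricts isomorphically to each fiber. This group is generated by the Poincar\'e dual of $S$, which can be supported arbitrarily close to $S$. Hence no fiber avoids $S$.

For a singular foliation these sheaves are not locally constant. A leaf fibers over a nearby singular leaf, and the comparison of the two involves cohomology with twisted coefficients. These coefficients need not extend to $M$, so they cannot be removed by passing to a cover of $M$. Section~\ref{sec:cohomology} deals with this point.

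\section{The foliated soul construction}\label{sec:construction}

In this section $M$ is complete with nonnegative curvature, $\F$ has closed leaves, and $\pi:M\to B$ is the projection on the leaf space.

\begin{lemma}\label{lem:busemann}
Let $c$ be a ray in $B$. For each $x\in M$ there is a ray $\sigma$ issuing from $x$ such that
\begin{equation}\label{eq:support}
b_c\circ\pi\ \ge\ b_c(\pi(x))+b_\sigma \quad\text{on } M.
\end{equation}
Consequently, $b_c\circ\pi$ is convex. If $B$ contains a line, then $M=M'\times\R$ and the last coordinate is basic.
\end{lemma}

\begin{proof}
Lift to $x$ minimizing segments from $\pi(x)$ to $c(t_i)$, where $t_i\to\infty$. A subsequence converges to a ray $\sigma$ along which $b_c\circ\pi$ grows with unit speed. Since $b_c\circ\pi$ is $1$-Lipschitz,
\[
b_c(\pi(z))\ \ge\ b_c(\pi(x))+s-d(z,\sigma(s))
\]
for all $z\in M$ and $s\ge0$. Letting $s\to\infty$ gives \eqref{eq:support}. Equality holds there at $x$, so $b_c\circ\pi$ is a supremum of convex functions.

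Now let $c_\pm$ be the two halves of a line in $B$, and let $\sigma_\pm$ be the halves of a lifted line. The same estimate gives $b_{c_\pm}\circ\pi\ge b_{\sigma_\pm}$. We have $b_{c_+}+b_{c_-}\le0$ by the triangle inequality and $b_{\sigma_+}+b_{\sigma_-}=0$ by Theorem~\ref{thm:CG}(4). Hence $b_{\sigma_+}=b_{c_+}\circ\pi$ is basic.
\end{proof}

\begin{proposition}\label{prop:core}
There is a nonempty closed, saturated, totally convex submanifold $M_0\subseteq M$ without boundary such that $\pi(M_0)$ is compact.
\end{proposition}

\begin{proof}
Fix $o\in B$. Let $D_0$ be the set on which $b_c\circ\pi\le0$ for all rays $c$ issuing from $o$. It is closed, saturated, contains $\pi^{-1}(o)$, and is totally convex by Lemma~\ref{lem:busemann}.

Suppose that $\pi(D_0)$ is unbounded. Minimizing segments from $o$ to points of $\pi(D_0)$ lift to geodesics with endpoints in $D_0$, so they lie in $\pi(D_0)$. In the limit we obtain a ray $c$ from $o$ contained in $\pi(D_0)$, which contradicts $b_c(c(t))=t$. Thus $\pi(D_0)$ is compact.

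Let $D_i$ be nonempty, closed, saturated and totally convex, with $\pi(D_i)$ compact and $\partial D_i\neq\emptyset$. The flows of compactly supported vector fields tangent to the leaves preserve $D_i$, and hence its boundary as a topological manifold. They generate a group that is transitive on each leaf. Therefore $\partial D_i$ is saturated and $d(\cdot,\partial D_i)$ is basic. This function attains its maximum on $D_i$ because $\pi(D_i)$ is compact.

Let $D_{i+1}$ be the set where the maximum is attained. It is closed and saturated, and it is totally convex by Theorem~\ref{thm:CG}(2). It has empty interior in $D_i$, since the distance decreases along a shortest segment to $\partial D_i$. Thus $\dim D_{i+1}<\dim D_i$, and after finitely many steps we reach a set $M_0$ without boundary.
\end{proof}

Since $M_0$ is totally geodesic and saturated, it is complete with nonnegative curvature, and $\F$ restricts to a singular Riemannian foliation of $M_0$.

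\section{Compactly supported cohomology of the leaves}\label{sec:cohomology}

No assumption on the curvature is made in this section. We denote by $N$ a complete Riemannian manifold, by $\F$ a singular Riemannian foliation of $N$ with closed leaves, and by $L_x$ the leaf through $x$.

\begin{theorem}\label{thm:top}
Assume that $N$ is simply connected and that $N/\F$ is compact. Let $r$ be the smallest integer with $H^r_c(N)\neq0$. Then, for every leaf $L$, we have $H^i_c(L)=0$ for $i<r$, and the restriction
\[
H^r_c(N)\longrightarrow H^r_c(L)
\]
is an isomorphism.
\end{theorem}

\subsection{Finite covers of the leaves}

Let $\kappa$ be the smallest integer such that $H^\kappa_c(L')\neq0$ for some finite cover $L'$ of some leaf. It exists because every leaf has an orientable finite cover. By the transfer, pullback to a finite cover is injective on $H^*_c$. For a Galois cover, its image is the subspace fixed by the deck group.

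Let $U$ be a tube around $L_0$, let $L\subseteq U$ be a leaf, and let $L'\to L$ be a finite cover. The composition $L'\to L_0$ is a fiber bundle with compact fibers. The connected components of its fibers form a finite cover $L_0'$ of $L_0$. This gives a factorization
\begin{equation}\label{eq:stein}
L'\xrightarrow{\ q\ }L_0'\longrightarrow L_0,
\end{equation}
in which $q$ is a fiber bundle with compact connected fiber $\Phi$.

\begin{lemma}\label{lem:leray}
The map $q^*:H^\kappa_c(L_0')\to H^\kappa_c(L')$ is an isomorphism.
\end{lemma}

\begin{proof}
The fiber metrics and the connection of Proposition~\ref{prop:tube} lift to $L'$. Hence $\pi_1(L_0')$ acts on $H^*(\Phi)$ through isometries of the compact manifold $\Phi$. The isometry group of $\Phi$ has finitely many components. So the local systems $R^jq_*\R$ become constant on a finite Galois cover $L_0''$ of $L_0'$.

By the transfer, $H^i_c(L_0';R^jq_*\R)$ embeds in $H^i_c(L_0'')\otimes H^j(\Phi)$. This vanishes for $i<\kappa$, by the definition of $\kappa$. Since $q$ is proper, there is a spectral sequence
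\[
E_2^{i,j}=H^i_c(L_0';R^jq_*\R)\ \Longrightarrow\ H^{i+j}_c(L').
\]
Its only possibly nonzero term of total degree $\kappa$ is $E_2^{\kappa,0}=H^\kappa_c(L_0')$. Every differential arriving there starts in a column $i<\kappa$, so the edge map $q^*$ is an isomorphism.
\end{proof}

\subsection{A local system on the ambient manifold}

For a connected manifold $X$ and a point $x\in X$, set
\[
\D(X)_x=\varinjlim H^\kappa_c(X').
\]
The limit is taken over the directed system of pointed finite covers $(X',x')\to(X,x)$, with the injective pullback maps as transition maps. Lifting a path $\gamma$ from $x$ to $y$ moves the base points of all covers and defines an isomorphism $\gamma_*:\D(X)_x\to\D(X)_y$. In this way $\D(X)$ is a local system on $X$, possibly of infinite rank. Galois covers are cofinal, and loops act on them by deck transformations. Therefore
\begin{equation}\label{eq:inv}
\D(X)_x^{\pi_1(X,x)}=H^\kappa_c(X).
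\end{equation}

Let $\varphi:X\to Y$ be a proper map of connected manifolds and let $(Y',y')$ be a pointed finite cover of $(Y,\varphi(x))$. The component $X'$ of $X\times_YY'$ through $(x,y')$ is a finite cover of $X$, and the map $X'\to Y'$ is proper. Pullback thus defines maps
\[
\varphi^*:\D(Y)_{\varphi(x)}\longrightarrow\D(X)_x .
\]
They are functorial and form a morphism of local systems $\varphi^{-1}\D(Y)\to\D(X)$. A proper homotopy $\varphi_t$ lifts to a proper homotopy of maps $X'\to Y'$. Hence, with $\gamma(t)=\varphi_t(x)$,
\begin{equation}\label{eq:homotopy}
\varphi_0^*=\varphi_1^*\circ\gamma_* .
\end{equation}

\begin{lemma}\label{lem:iso}
Let $U$ be a tube around $L_0$, with projection $p$. For each $x\in U$, the map
\[
(p|_{L_x})^*:\D(L_0)_{p(x)}\longrightarrow\D(L_x)_x
\]
is an isomorphism.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:leray}, a class on a finite cover $L'$ of $L_x$ is the pullback of a class on the cover $L_0'$ in \eqref{eq:stein}. So the map is onto.

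Conversely, let $L_1$ be a finite cover of $L_0$, and let $L'$ be a component of $L_x\times_{L_0}L_1$. The map $L'\to L_1$ is the composition of $q:L'\to L_0'$ with a finite covering $L_0'\to L_1$. Both maps are injective on $H^\kappa_c$. Since the transition maps are injective as well, $(p|_{L_x})^*$ is injective.
\end{proof}

\begin{proposition}\label{prop:glue}
The spaces $\D_x:=\D(L_x)_x$, $x\in N$, are the stalks of a local system $\D$ on $N$. For each tube $U$ around a leaf $L_0$, the maps of Lemma~\ref{lem:iso} form an isomorphism of local systems $p^{-1}\D(L_0)\to\D|_U$. In particular, $\D|_{L}=\D(L)$ for every leaf $L$.
\end{proposition}

\begin{proof}
Denote by $\psi_U$ the family of isomorphisms in Lemma~\ref{lem:iso}. It puts the structure of a local system on $(\D_x)_{x\in U}$. We have to show that these structures agree on overlaps. The intersection of two tubes is open and saturated, so it is a union of smaller tubes. It is therefore enough to compare a tube $U$ around $L_0$ with a tube $U_1\subseteq U$ around another leaf $L_1$.

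Let $p$ and $p_1$ be the two projections. Let $h_t$ be the radial contraction of $U_1$, with $h_0=\mathrm{id}$ and $h_1=p_1$. For $y\in U_1$, the maps $p\circ h_t:L_y\to L_0$ move points by a uniformly bounded distance in $N$. Both leaves are closed and $N$ is complete, so this homotopy is proper. Set $\gamma_y(t)=p(h_t(y))$. Then \eqref{eq:homotopy} gives
\[
(p|_{L_y})^*=(p_1|_{L_y})^*\circ(p|_{L_1})^*\circ(\gamma_y)_* ,
\]
that is,
\[
\psi_{U_1}^{-1}\circ\psi_U=(p|_{L_1})^*\circ(\gamma_y)_*\qquad\text{at } y.
\]
The path $\gamma_y$ depends continuously on $y$, and $(p|_{L_1})^*$ is a morphism of local systems on $L_1$. Thus $\psi_{U_1}^{-1}\circ\psi_U$ is a morphism of local systems on $U_1$, as required.
\end{proof}

\subsection{Restriction to the leaves}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Since $N$ is simply connected, $\D$ is constant. Let $W$ be its space of global sections. We have $W\neq0$ by the choice of $\kappa$. The restriction $\D(L)$ of $\D$ to any leaf is constant too, so \eqref{eq:inv} provides isomorphisms $\iota_L:H^\kappa_c(L)\to W$. By Proposition~\ref{prop:glue},
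\begin{equation}\label{eq:compat}
\iota_L\circ(p|_L)^*=\iota_{L_0}
\end{equation}
whenever $L$ lies in a tube around $L_0$.

Let $\pi:N\to B=N/\F$ be the projection, and consider the direct images with proper supports $R^j\pi_!\R$. We refer to \citet[Chapter~II]{KS90} for the following two facts, which hold for any continuous map of locally compact Hausdorff spaces. The stalk of $R^j\pi_!\R$ at a leaf $L$ is $H^j_c(L)$, and there is a spectral sequence
\begin{equation}\label{eq:ss}
E_2^{i,j}=H^i_c(B;R^j\pi_!\R)\ \Longrightarrow\ H^{i+j}_c(N).
\end{equation}
In particular, $R^j\pi_!\R=0$ for $j<\kappa$.

Let $U$ be a tube around $L_0$ and let $\omega$ be a closed $\kappa$-form on $L_0$ with compact support. The support of $p^*\omega$ meets the preimage of every compact subset of $\pi(U)$ in a compact set. Hence $p^*\omega$ defines a section of $R^\kappa\pi_!\R$ over $\pi(U)$, whose value at $L$ is $(p|_L)^*[\omega]$. By \eqref{eq:compat}, the maps $\iota_L$ take these sections to constant ones. They therefore identify $R^\kappa\pi_!\R$ with the constant sheaf $W$.

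The space $B$ is compact and connected, so $E_2^{0,\kappa}=W$. All rows of \eqref{eq:ss} below $\kappa$ vanish. Consequently $H^i_c(N)=0$ for $i<\kappa$, and the edge map $H^\kappa_c(N)\to E_2^{0,\kappa}$ is an isomorphism. Its composition with evaluation at $L$ is the restriction to $L$. Thus $r=\kappa$ and the theorem follows.
\end{proof}

\begin{corollary}\label{cor:meets}
Under the hypotheses of Theorem~\ref{thm:top}, let $S\subseteq N$ be a compact submanifold without boundary whose inclusion is a homotopy equivalence. Then every leaf meets $S$ and has codimension at most $\dim S$.
\end{corollary}

\begin{proof}
Both $N$ and $S$ are simply connected, hence orientable. Poincar\'e duality gives $H^i_c(N)\cong H_{\dim N-i}(S;\R)$. Thus $r=\dim N-\dim S$, and the Poincar\'e dual $u\in H^r_c(N)$ of $S$ is nonzero. By Theorem~\ref{thm:top}, $u|_L\neq0$ for every leaf $L$, so $\dim L\ge r$. The class $u$ has a representative supported in any given neighborhood of $S$. If the closed set $L$ were disjoint from $S$, we would get $u|_L=0$.
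\end{proof}

\section{The soul theorem}\label{sec:soul}

\subsection{Compact leaf spaces}

In nonnegative curvature, the splitting theorem allows us to drop the assumption on the fundamental group.

\begin{theorem}\label{thm:compact}
Let $N$ be complete with nonnegative curvature, and let $\F$ be a singular Riemannian foliation of $N$ with closed leaves and compact leaf space. Then every soul $S$ of $N$ meets every leaf, and all leaves have codimension at most $\dim S$.
\end{theorem}

\begin{proof}
Let $\widetilde N$ be the universal cover and $\Gamma$ its deck group. The components of the preimages of the leaves form a singular Riemannian foliation $\widetilde\F$ with closed leaves. The group $\Gamma$ acts isometrically and cocompactly on $\widetilde N/\widetilde\F$.

\emph{Step 1: splitting off the horizontal Euclidean factor.}
Let $E$ be the space of parallel vector fields on $\widetilde N$ that are everywhere orthogonal to the leaves. By the de Rham decomposition theorem, $\widetilde N=N'\times E$ with $N'$ simply connected. Since the leaves are connected, each lies in a slice $N'\times\{e\}$.

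Translations by elements $w\in E$ map leaves to leaves. Indeed, let $x,x'$ lie in one leaf. By equidistance, the leaf through $x+w$ contains a point at distance at most $|w|$ from $x'$. That point lies in the same slice as $x'+w$, so it equals $x'+w$.

Hence $\widetilde\F$ is the product of a foliation $\F'$ of $N'$ with the foliation of $E$ by points. The group $\Gamma$ preserves the splitting, and it acts isometrically and cocompactly on both $B'=N'/\F'$ and $E$.

The space $B'$ is compact. Otherwise it would contain a line, as does every noncompact proper geodesic space with a cocompact group of isometries. Lemma~\ref{lem:busemann} would then give a nonzero parallel field on $N'$ orthogonal to $\F'$, contrary to the definition of $E$.

\emph{Step 2: each slice contains a soul lying over $S$.}
The preimage $\widetilde S$ of $S$ is a closed, totally convex, $\Gamma$-invariant submanifold without boundary. Let $\varphi:\widetilde S\to E$ be the projection. We have $\varphi(\exp_xv)=\varphi(x)+d\varphi_x(v)$ for $v\in T_x\widetilde S$. So the image of $\varphi$ is the affine subspace $\varphi(x)+d\varphi_x(T_x\widetilde S)$, for any $x\in\widetilde S$. The distance to this subspace is a $\Gamma$-invariant function on $E$, and it is bounded by cocompactness. Therefore $\varphi$ is a surjective submersion.

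Fix $e\in E$. The set $S'=\widetilde S\cap(N'\times\{e\})$ is a nonempty closed totally convex submanifold without boundary, of dimension $\dim S-\dim E$. Let $S''$ be a soul of $S'$. Then $S''$ is also a soul of $N'\times\{e\}$.

\emph{Step 3: conclusion.}
By Theorem~\ref{thm:CG}(3), Corollary~\ref{cor:meets} applies to $S''\subseteq N'\times\{e\}$. Every leaf in this slice thus meets $S''\subseteq\widetilde S$. Its codimension in $\widetilde N$ is at most
\[
\dim E+\dim S''\le\dim E+\dim S'=\dim S .
\]
Since $e$ was arbitrary, the theorem follows by projecting to $N$.
\end{proof}

\subsection{Arbitrary foliations}

\begin{theorem}[Foliated soul theorem]\label{thm:main}
Let $M$ be complete with nonnegative curvature and let $\F$ be a singular Riemannian foliation of $M$.
\begin{enumerate}
\item There is a nonempty closed, saturated, totally convex submanifold $M_0$ without boundary in which the leaf closures form a compact space.
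\item Let $M_0$ be any such submanifold and $S$ any soul of $M_0$. Then $S$ is a soul of $M$, and it meets the closure of every leaf in $M_0$. These closures have codimension at most $\dim S$ in $M_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \citet{AR17}, we may replace $\F$ by the foliation by leaf closures; this does not change the closed saturated sets. Then (1) is Proposition~\ref{prop:core}. A totally convex subset of $M_0$ is totally convex in $M$, so $S$ is a soul of $M$. The rest of (2) is Theorem~\ref{thm:compact} for $N=M_0$.
\end{proof}

By \citet{Pe94}, the hypothesis of the next statement holds if $M$ is noncompact and all sectional curvatures are positive at one point.

\begin{corollary}\label{cor:point}
If the soul of $M$ is a point, then every singular Riemannian foliation of $M$ has a totally convex leaf closure.
\end{corollary}

\begin{proof}
All souls of $M$ are points. So the point $S$ lies in every leaf closure in $M_0$, and $M_0$ is a single leaf closure.
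\end{proof}

\begin{corollary}\label{cor:positive}
Let $M$ be complete and noncompact with positive sectional curvature. A singular Riemannian foliation of $M$ either has dense leaves or has a leaf consisting of one point.
\end{corollary}

\begin{proof}
We may assume that the leaves are closed and that there is more than one. By Corollary~\ref{cor:point} there is a totally convex leaf $L$. By Theorem~\ref{thm:compact} the leaf space is noncompact, so it contains a ray $c$.

Choose $x\in L$ and a ray $\sigma$ as in Lemma~\ref{lem:busemann}. Since $b_c\circ\pi$ is constant on $L$, inequality \eqref{eq:support} gives $b_\sigma\le0$ on $L$. Thus $\sigma|_{[0,s]}$ is a shortest path from $L$ to $\sigma(s)$ for every $s>0$.

Suppose that $\dim L>0$, and let $v$ be a parallel unit field along $\sigma$ with $v(0)\in T_xL$. Since $L$ is totally geodesic, the second variation formula for the field $(1-t/s)\,v(t)$ yields
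\[
0\ \le\ \frac1s-\int_0^s\Bigl(1-\frac ts\Bigr)^2\sec\bigl(v(t),\sigma'(t)\bigr)\,dt .
\]
The right-hand side is negative for large $s$. Hence $L$ is a point.
\end{proof}

\section{Comparison with the soul construction in the base}\label{sec:comparison}

For a submersion, the construction of Section~\ref{sec:construction} is the lift of the classical one. This is the remaining ingredient for Theorem~\ref{thm:sub}.

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
The fibers of $\pi$ are the closed leaves of a Riemannian foliation with leaf space $B$. The base is complete, and it has nonnegative curvature by O'Neill's formula. Let $C_i\subseteq B$ be the sets of Section~\ref{sec:sub}, and let $D_i\subseteq M$ be those in the proof of Proposition~\ref{prop:core}, both starting from the same point $o$.

We claim that $D_i=\pi^{-1}(C_i)$ for all $i$. For $i=0$ this is the definition. If it holds for $i$, then $D_i$ is locally the product of $C_i$ with a fiber, so $\partial D_i=\pi^{-1}(\partial C_i)$. Hence $d(x,\partial D_i)=d(\pi(x),\partial C_i)$ for $x\in D_i$, and the claim follows for $i+1$.

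The two constructions therefore stop at the same step, and $M_0=\pi^{-1}(\Sigma)$ is totally convex. By Theorem~\ref{thm:main}, each soul $S$ of $M_0$ is a soul of $M$ and meets every fiber over $\Sigma$. This means that $\pi(S)=\Sigma$.
\end{proof}

\begin{remark}
The proof shows that $\pi|_S:S\to\Sigma$ is onto, but it gives no information on its differential. Example~\ref{ex:screw} shows that $\pi|_S$ need not be a Riemannian submersion. We do not know whether it is always a submersion.
\end{remark}

\section{Examples}\label{sec:examples}

\begin{example}\label{ex:screw}
Let $\R$ act on $M=S^2\times\R$ by rotating the first factor by the angle $t$ and translating the second by $t$. The quotient is a sphere $B$ with metric
\[
d\rho^2+\frac{\sin^2\rho}{1+\sin^2\rho}\,d\theta^2 .
\]
The souls of $M$ are the spheres $S^2\times\{z\}$. Each is mapped diffeomorphically onto $B$, and none isometrically.
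\end{example}

\begin{example}
Let $\R$ act on $\R^3$ by screw motions around the vertical axis. The quotient is a plane $B$ with metric $d\rho^2+\rho^2(1+\rho^2)^{-1}d\theta^2$ and curvature $3(1+\rho^2)^{-2}$. The soul determined by the origin is the origin, and $M_0$ is the axis.

Every point of $\R^3$ is a soul. In $B$, the parallels have length less than $2\pi$ and the curvature tends to zero. So distant points of $B$ are base points of geodesic loops, and they are not souls. Thus it is not true that \emph{every} soul of $M$ is mapped to a soul of $B$.
\end{example}

\begin{example}
Let $S^1\times\R$ act on $N=S^3\times\R\subseteq\mathbb C^2\times\R$ by
\[
(e^{i\theta},t)\cdot(z_1,z_2,s)=(e^{i\theta}z_1,e^{it}z_2,s+t).
\]
The orbits are closed and the orbit space is compact. The orbits with $z_1\neq0$ are cylinders, and those with $z_1=0$ are diffeomorphic to $\R$. Here $r=1$. All leaves have $H^1_c\cong\R$, while $H^2_c$ jumps at the singular ones. The singular leaves have codimension $3$, which is the dimension of the soul, so they attain the bound of Theorem~\ref{thm:compact}.
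\end{example}

\begin{example}
Let $N$ be the open flat M\"obius band, foliated by the lines orthogonal to its soul. Then $H^*_c(N)=0$, while $H^1_c(L)\cong\R$ for every leaf $L$. So Theorem~\ref{thm:top} needs the assumption on $\pi_1(N)$, although Theorem~\ref{thm:compact} does not.
\end{example}

\begin{example}
The covering $\R^n\to\R^n/\Z^n$ shows that the fibers in Theorem~\ref{thm:sub} must be connected.

Theorem~\ref{thm:compact} also fails for equidistant decompositions into connected sets that are not submanifolds without boundary. The following spiral is of the kind described in \citet{KL22}. Let $T(t)=d(t,4\Z)$ and $a_\pm=(\pm1,0)\in\R^2$. Define $f:\R^2\to[0,2]$ by
\[
f(x)=T(|x-a_-|)\quad\text{if } x_2\ge0,\qquad f(x)=T(|x-a_+|+2)\quad\text{if } x_2\le0 .
\]
The two formulas agree on the horizontal axis. The fibers are equidistant connected spirals made of half circles, and the space of fibers is the compact interval $[0,2]$. A soul of $\R^2$ is a point and meets only one of them. The two extreme fibers have endpoints at $a_\pm$.
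\end{example}

\appendix
\section{Tubes around closed leaves}

We prove Proposition~\ref{prop:tube}, using two known properties of a singular Riemannian foliation of a complete manifold.

\medskip
\noindent\textbf{1.)} \emph{Linearization} (\citet{MR19}). Near each point of a leaf $L_0$ there are vector fields tangent to the leaves that restrict to a frame of $L_0$ and whose flows, read through the normal exponential map, are linear isometries between the normal spaces of $L_0$.

\medskip
\noindent\textbf{2.)} \emph{Equifocality} (\citet{AT08}, \citet{LT10}). Let $\gamma_1,\gamma_2$ be geodesics orthogonal to the leaves. If $\gamma_1(s)$ and $\gamma_2(s)$ lie in a common leaf for each $s$ near $0$, then they do so for each $s\in\R$.

\begin{proof}[Proof of Proposition~\ref{prop:tube}]
The vector fields in 1.) define local metric connections on the normal bundle $\nu L_0$. A partition of unity on $L_0$ combines them into a global metric connection. Let $v(t)$, $t\in[0,1]$, be a parallel field along a curve in $L_0$. For small $s$, the curve $t\mapsto\exp(sv(t))$ is locally an integral curve of a time-dependent combination of vector fields tangent to the leaves. So it stays in one leaf. By 2.), this holds for all $s$.

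Fix $x_0\in L_0$. Since $L_0$ is closed and embedded, there is $\varepsilon>0$ such that $d(\exp v,L_0)=|v|$ for all $v\in\nu_{x_0}L_0$ with $|v|\le2\varepsilon$. Every normal vector can be transported to $x_0$, and the distance to $L_0$ is basic. Hence the same equality holds in all fibers of $\nu L_0$. The normal geodesics therefore minimize the distance to $L_0$ beyond time $\varepsilon$. It follows that the normal exponential map is injective and has no critical points on $\{|v|<\varepsilon\}$. Its image is $U$ by completeness. This proves (1).

Let $L\subseteq U$ be a leaf. Under this diffeomorphism, $L$ corresponds to a closed submanifold of the bundle of normal vectors of length $d(L,L_0)$. This submanifold is invariant under parallel transport. Thus $p:L\to L_0$ is a proper surjective submersion, hence a fiber bundle with compact fibers. Parallel transport is an isometry for the metrics that these fibers inherit from the normal spaces. This proves (2).
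\end{proof}

\end{document}
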